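\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\A{\mathcal A}
\def\J{\mathcal J}
\def\L{\mathcal L}
\def\N{\mathcal N}
\def\O{\mathcal O}
\def\R{\mathcal R}
\def\Z{\mathcal Z}
\def\cM{\mathcal M}
\def\M{{\overline{\mathcal M}}}
\def\fG{\mathfrak G}
\def\fQ{\mathfrak Q}
\def\fT{\mathfrak T}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\SS{\mathbb S}
\def\a{\alpha}
\def\gL{\Lambda}
\def\git{/\!\!/}
\def\tilde{\widetilde}
\def\ev{\operatorname{ev}}
\def\ch{\operatorname{ch}}
\def\Pic{\operatorname{Pic}}
\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}

\title[Quantum K-theory of GIT quotients]
{Permutation-equivariant \\ quantum K-theory of GIT quotients. \\ The reduction theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $Y=X\git G$ be a free projective quotient of a semi-projective manifold by a connected reductive group. We apply $q$-difference shift operators to the equivariant K-theoretic J-function of $X$, sum over the cocharacters of $G$, and prove that the result parameterizes the entire range of the permutation-equivariant J-function of $Y$. This gives a $q$-hypergeometric description of the genus-0 theory of all such quotients of vector spaces, the abelian/non-abelian correspondence conjectured by Givental and Yan, and a mirror theorem for non-split Grassmann bundles. The proof rests on a wall-crossing formula valid in all genera.
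\end{abstract}

\maketitle

\section*{Preface}

In \cite{G1}, Givental introduced permutation-equivariant quantum K-theory and showed that the small J-function of the point is a $q$-exponential. He also named two aims for the subject: to locate $q$-hypergeometric series among its invariants, and to understand what finite-difference operators do in it. The theorem below addresses both. It says that the J-function of a quotient $X\git G$ is a sum of finite-difference operators applied to the J-function of $X$. The $q$-hypergeometric series are what this sum becomes when $X$ is a vector space.

The range of the J-function has been described for toric manifolds \cite{G5}, Grassmannians \cite{GY} and flag manifolds \cite{Yan}, using torus actions on these spaces. For a general quotient $V\git G$ of a vector space, one point of the range is known, by the results of Wen \cite{Wen} and Zhang--Zhou \cite{ZZ}. Yan \cite{Yan} posed the problem of describing the whole range, and Givental and Yan \cite{GY} conjectured that for non-singular quotients it comes from the quotient by a maximal torus. For projective $X$, Gonz\'alez and Woodward \cite{GW} compared K-theoretic graph potentials by means of a quantum Kirwan map. The interaction of that map with shift operators, K-theory included, is studied in the recent preprint \cite{QKS}. Our formula is the K-theoretic and non-abelian counterpart of the {\em reduction conjecture} in quantum cohomology, due to Iritani and Sanda \cite{Ir}. For the cohomological mirror theorems for projective and flag bundles see \cite{IK,CK}.

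We assume no positivity of $c_1$ and no torus action on the quotient. We do restrict ourselves to free quotients and to algebraic K-theory with rational coefficients.

The proof develops the argument of \cite{G1}, where $\M_{0,n+1}$ is blown down to a projective space and correlators become Hilbert series. We contract rational tails in order of increasing degree. The shape of the resulting wall-crossing formula is that of \cite{Zh,ZZ}, where $X$ is affine. In place of the master space used there we use Serre's vanishing theorem on the stack sitting on the wall. This is an elementary form of non-abelian localization \cite{TW,HL}, and an approach to quasimaps to projective space along such lines was proposed by Stephens \cite{St}. Gauged maps with bubbles are taken from \cite{Wo,GW}, and the weighted blow-ups of Lemma 2 go back to \cite{MM}. The final fixed point computation follows \cite{Ir2} for shift operators and \cite{Web} for roots.

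\section*{J-functions and shift operators}

Let $G$ be a connected reductive group over $\CC$, with maximal torus $T$ and Weyl group $W$. Let $X$ be a smooth $G$-variety which is {\em semi-projective}: it is projective over $X_0=\Spec H^0(X,\O)$, and some action of $\CC^\times$, commuting with $G$, contracts $X_0$ to a point. Projective manifolds and vector spaces are examples. Fix an ample $G$-linearized line bundle $H$. We assume that $G$ acts freely on $X^{ss}\neq\emptyset$ and that $Y=X^{ss}/G$ is projective. Replacing $H$ by a power, we arrange that $\bigoplus_m H^0(X,H^m)$ is generated in degrees $0$ and $1$, and that invariant sections $\sigma_0,\dots,\sigma_N$ of $H$ vanish exactly on the unstable locus and embed $Y$ in $\PP^N$.

We write $K$ for algebraic K-theory tensored with $\QQ$, and $\lambda^\a$ for the characters of $T$. The restriction $\kappa:K_G(X)\to K_G(X^{ss})=K(Y)$ is onto, and $K_G(X)=K_T(X)^W$. By the Bia{\l}ynicki-Birula decomposition $K_T(X)$ is free over $K_T(pt)$. So it embeds in $\bigoplus_F K(F)\otimes\QQ(\lambda)$, where $F$ runs over the components of $X^T$.

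Curve classes, in $X$ or in $Y$, are regarded as elements of the group $\Hom(\Pic^GX,\ZZ)$. The ground ring $\gL$ is a $\lambda$-algebra over $\QQ$, complete with respect to a multiplicative filtration $\gL_+=\gL^{\geq1}\supset\gL^{\geq2}\supset\cdots$ such that $\Psi^r\gL^{\geq p}\subset\gL^{\geq rp}$. It contains the monomials $Q^\beta\in\gL^{\geq\beta(H)}$ for $\beta(H)>0$, with $\Psi^rQ^\beta=Q^{r\beta}$. An {\em input} for $Y$ is an element $v\in K(Y)[q^{\pm1}]\otimes\gL_+$ of the completed tensor product. The J-function is
\[ \J_Y(v)=1-q+v(q)+\sum_{d,n}Q^d\,(\ev_0)_*\Big(\frac{\O^{virt}}{1-qL_0}\prod_{i=1}^n v(L_i)\Big)^{S_n}, \]
where $\ev_0:\M_{0,1+n}(Y,d)\to Y$, and the coefficients of $v(L_i)$ are pulled back by $\ev_i$. The terms of the last sum are rational functions of $q$, regular at $0$ and vanishing at $\infty$. We identify them with their expansions at $q=0$. The range of $\J_Y$ is the {\em cone} $\L_Y$. The same formula defines $\J_X(t)$ for $t\in K_G(X)[q^{\pm1}]\otimes\gL_+$, since $\ev_0$ is proper. By fixed point localization, the coefficients of $\J_X(t)|_F$ are rational functions of $\lambda$ and $q$.

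The $S_n$-invariants are understood as in \cite{G1}. Suppose the input is a sum of terms $xEq^m$, where $E$ is a vector bundle and $x$ is a variable with $\Psi^rx=x^r$. Then the product over the marked points is an honest $S_n$-equivariant bundle, graded by monomials in the $x$'s. For a general input $\sum\nu_aE_aq^{m_a}$ the result is a universal polynomial in the $\Psi^r(\nu_a)$. It is determined by the special case, because power sums in many variables are independent. In proving identities we may therefore take $t$ of the special kind. We will also use the {\em binomial formula} (\cite{G1}, Example 5): placing $v'+v''$ at unordered points amounts to placing $v'$ and $v''$ at two unordered groups of points. It implies that a graded complex, placed at unordered points with the Koszul sign rule, acts through its K-class.

Put $\wedge(E)=\sum(-1)^i\wedge^iE$, and for $a\in\ZZ$
\[ (E)_a=\frac{\prod_{j\leq a}\wedge(q^jE^\vee)}{\prod_{j\leq0}\wedge(q^jE^\vee)}. \]
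Let $N_F=\bigoplus_\a N_\a$ be the weight decomposition of the normal bundle of $F$. For a cocharacter $\xi$ of $T$, let $\beta_F(\xi)$ be the curve class whose value on a line bundle is the pairing of $\xi$ with the weight of this bundle on $F$. Define the $\gL$-linear {\em shift operator} $\SS^\xi$ and the {\em root factor} $\Delta_\xi$ by
\[ (\SS^\xi f)|_F=Q^{\beta_F(\xi)}\,\frac{f|_F(\lambda q^{-\xi},q)}{\prod_\a(N_\a)_{\a(\xi)}},\qquad
\Delta_\xi=\prod_{\text{roots}\ \a}(\lambda^\a)_{\a(\xi)}. \]
Here $\lambda q^{-\xi}$ stands for the substitution $\lambda^\a\mapsto\lambda^\a q^{-\a(\xi)}$. Such expressions are read term by term, according to the curve class and the degree in $t$.

\medskip

{\tt Theorem 1.} {\em Let $t\in K_G(X)[q^{\pm1}]\otimes\gL_+$. For each $W$-orbit $O$ of cocharacters, the expansion of $\sum_{\xi\in O}\Delta_\xi\SS^\xi\J_X(t)$ at $q=0$ has coefficients in $K_G(X)$. The series
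\[ I(t)=\sum_O\kappa\Big(\sum_{\xi\in O}\Delta_\xi\,\SS^\xi\J_X(t)\Big) \]
is defined over $\gL$, converges there, and equals $\J_Y(\mu(t))$ for some input $\mu(t)$. Every input for $Y$ is of the form $\mu(t)$. Thus the range of $I$ is exactly $\L_Y$.}

\medskip

The input $\mu(t)$ is read off from $I(t)$: the Laurent polynomial part of $I(t)$ is $1-q+\mu(t)$.

\medskip

{\tt Example 1.} Let $\CC^\times$ scale $X=\CC^n$. Then $\J_X(0)=1-q$, and $\kappa(\lambda^{-1})=P$ is the Hopf bundle on $Y=\PP^{n-1}$. The terms with $\xi<0$ contain the factor $(1-P)^n=0$. We obtain the familiar series
\[ I(0)=(1-q)\sum_{\xi\geq0}\frac{Q^\xi}{(1-Pq)^n\cdots(1-Pq^\xi)^n}. \]

\medskip

The next four sections prove Theorem 1.

\section*{Gauged maps}

A {\em gauged map} of genus $g$ consists of
\begin{itemize}
\item a prestable curve $C$ of genus $g$ with $r$ marked points, called {\em heavy}, and a principal $G$-bundle $P$ over $C$;
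\item a prestable curve $\tilde C$ of genus $g$ with $n$ unordered marked points $p_i$, called {\em light}, and a stable map $u:\tilde C\to P\times_GX$.
\end{itemize}
The induced map $\rho:\tilde C\to C$ must be an isomorphism, except that it may contract some trees of rational curves, the {\em bubbles}. No bubble or light point may lie over a node or a heavy point. Over the nodes, the heavy points and the generic points of $C$, the map $u$ must take values in $X^{ss}$. We always assume $g\geq1$ or $r\geq1$. The {\em class} $\beta$ sends $E\in\Pic^GX$ to $\deg u^*E$, and the {\em degree} is $e=\beta(H)+n$. Since the $\sigma_i$ do not all vanish on any component of $C$, either $\beta(H)>0$ or $\beta=0$.

Gauged maps form an open substack $\fG$ of a derived mapping stack over the smooth stack of the data $(C,P,\tilde C)$. It is quasi-smooth. Indeed, the tangent complex of the target $P\times_GX$ has only a sheaf in degree $0$ and a sheaf in degree $1$ supported over the nodes, where $\rho$ is an isomorphism. Let $\O^{virt}$ be the structure sheaf of $\fG$, and put
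\[ \A=Q^\beta\,\O^{virt}\otimes\prod_{i=1}^nt(L_{p_i}), \]
where the coefficients of $t$ are pulled back by the evaluation maps to $[X/G]$. We need two properties of $\A$.

(a) Where there are no bubbles and no light points, and $u$ lands in $X^{ss}$, the stack $\fG$ is the derived stack of maps to $Y$. There $\O^{virt}$ represents the usual virtual structure sheaf \cite{Lee,STV,MR}.

(b) Near a node of $C$, a gauged map is just a map to $Y$. Hence the derived pull-back to $\fG$ of a boundary stratum of the stack of curves $C$ is the fiber product, over copies of $Y$, of the stacks $\fG$ of the pieces. On it $\A$ is the external tensor product, equivariantly under permutations of the pieces.

A {\em quasimap} is a pointed prestable curve $C$ with a line bundle $\cM$ and sections $s_0,\dots,s_N$. Their common zeroes, the {\em base points}, must be finite in number and distinct from the nodes and marked points. The {\em length} of a base point is the least order of vanishing of the $s_i$. Let $\fQ$ be the stack of quasimaps which send the marked points to $Y\subset\PP^N$.

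A gauged map determines a quasimap of degree $e$, its {\em shadow}, by the construction of \cite{PR}. The bundle $\tilde\cM=u^*H(\sum p_i)$ has non-negative degree on the components of the bubbles, and the $\sigma_i$ give sections of it. The sheaf $\rho_*\tilde\cM$ is flat over the base, has rank one, and has locally a free resolution of length one. Take $\cM=\det\rho_*\tilde\cM$, and let $s_i$ be the determinant of $\sigma_i:\O\to\rho_*\tilde\cM$. A bubble adds its $\tilde\cM$-degree to the length of the point under it. So the shadow has no base points exactly in the situation (a).

\medskip

{\tt Lemma 1.} {\em The shadow map from the classical truncation of $\fG$ to $\fQ$ is proper, with finite relative automorphism groups.}

\medskip

{\tt Proof.} An automorphism of $P$ preserving $u$ is trivial, since $G$ acts freely on $X^{ss}$. Automorphisms of $\tilde C$ preserving $u$ are finite in number by stability.

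We check boundedness, as in \cite{CKM}. After removal of base points the shadow is a map to $Y$. The bundle $P$ is a modification, at the base points, of the bundle induced from $X^{ss}\to Y$. It suffices to bound the type of each modification. Embed $\hat X=\Spec\bigoplus H^0(X,H^m)$ in a representation $V_0\oplus V_1$, using generators of degrees $0$ and $1$. Near a base point $z=0$ on $C$, lift $u$ to a regular map $\hat u$ into $\hat X$. Then $\hat u=z^a\gamma(z)\hat v(z)$, where $z^a$ scales $V_1$, the number $a$ is at most the length, $\hat v$ is regular with $\hat v(0)$ stable, and $\gamma\in G(\CC(\!(z)\!))$. Write $\gamma=\gamma_1z^\xi\gamma_2$ with $\gamma_1,\gamma_2$ regular. Since $\hat u$ is regular, $\a(\xi)\geq-a$ for every weight $\a$ occurring in $\gamma_2(0)\hat v(0)$. By stability, the convex hull of these weights contains $0$ in its interior. Only finitely many sets of weights occur, so $|\xi|\leq\text{const}\cdot a$. Thus the bundles $P$ form a bounded family. So do the sections of $P\times_GX_0$, and then the stable maps $u$ of given degree.

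Now take a family of quasimaps over a discrete valuation ring, lifted to a gauged map over the generic point. Off the base locus the family maps to $Y$, and this supplies $P$ and $u$. Together with the generic fiber, it defines $P$ outside finitely many points, at which the total space of $C$ is a regular surface. As $G$ is reductive, $P$ extends uniquely over these points. By Hartogs' theorem so does the induced section of $P\times_GX_0$. Hence, after a finite base change, $u$ has a unique stable limit. Off the base locus this limit is the graph of the section already constructed; otherwise, replacing it there by the graph would give a second stable limit. Over the base points the fibers of $\rho$ are points or trees of rational curves, since the genus is preserved. So the limit is a gauged map. Its shadow agrees with the given family outside finitely many regular points, hence everywhere. $\square$

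\medskip

In particular, the direct image of $\A$ on $\fQ$ is, in each degree, a locally bounded complex with coherent cohomology.

\section*{Contracting tails}

From now on we require $\cM$ to have positive degree on every component on which $\omega_{\log}$ has degree $\leq0$. A {\em tail} is a smooth rational component with exactly one special point, and a {\em $k$-tail} is a tail of degree $k$. Define open substacks of $\fQ$:
\begin{align*}
\fQ^k:&\quad\text{all lengths are $\leq k$, and all tails have degree $>k$;}\\
\fQ^{[k]}:&\quad\text{all lengths are $\leq k$, and all tails have degree $\geq k$.}
\end{align*}
For fixed $(g,r,e)$ and $k\geq0$, the stack $\fQ^k$ is closed in the stack of $\varepsilon$-stable quasimaps to $\PP^N$ with $k\leq1/\varepsilon<k+1$. It is therefore a proper Deligne--Mumford stack \cite{To,CKM}.

For $k\geq1$ the stack $\fQ^{[k]}$ contains both $\fQ^k$ and $\fQ^{k-1}$ as open substacks. Set aside the case $(g,r,e)=(0,1,k)$, in which the whole curve is a $k$-tail. In all other cases the $k$-tails are unmarked. Contracting them to base points of length $k$, by the determinant construction above, gives a morphism $c:\fQ^{[k]}\to\fQ^k$. It does not affect the evaluation maps and cotangent lines at the marked points. Let $D\subset\fQ^{[k]}$ be the pull-back, from the stack of curves with degrees, of the divisor of curves having a $k$-tail.

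\medskip

{\tt Lemma 2.} {\em Over a suitable \'etale neighborhood $S$ of any point of $\fQ^k$, the stack $\fQ^{[k]}$ is $[\Spec\R/(\CC^\times)^j]$, where $\R$ is a tensor product over $\O_S$ of $j$ algebras of the form
\[ \O_S[\tau,h'_{il}]/(h_{il}-\tau^lh'_{il}),\qquad h_{il}\in\O_S,\quad 1\leq l\leq k. \]
Each algebra is graded by its own factor of the torus, with $\deg\tau=-1$ and $\deg h'_{il}=l$. The product of the $\tau$'s is the equation of $D$, and $\fQ^k$ is the complement of $D$. The substack $\fQ^{k-1}$ is the locus where, in each of the $j$ factors, some $h'_{il}$ is non-zero.}

\medskip

{\tt Proof.} Let the given quasimap have $j$ base points of length $k$. After a linear change of coordinates in $\PP^N$, the section $s_0$ vanishes to order exactly $k$ at each of them. Over a small $S$, choose near each of these points a coordinate $z$ on $C$, and trivialize $\cM$ so that $s_0$ becomes a monic polynomial. Translating $z$ and dividing with remainder, we get
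\[ s_0=z^k+\sum_{l=2}^kh_{0l}z^{k-l},\qquad s_i=g_is_0+\sum_{l=1}^kh_{il}z^{k-l}\quad(i>0), \]
with $g_i$ regular. After shrinking $S$, every base point of length $k$ is a zero of one of these $j$ polynomials $s_0$, and each accounts for at most one such point. So the $j$ points can be treated separately.

Given $\tau$ and $h'_{il}$ with $h_{il}=\tau^lh'_{il}$, replace $C$ near the point by the curve $z=\tau w$ in $C\times\PP^1$. Put
\[ s'_0=w^k+\sum h'_{0l}w^{k-l},\qquad s'_i=g_is'_0+\sum h'_{il}w^{k-l}. \]
Then $s_i=\tau^ks'_i$. Near $w=\infty$ use the functions $s'_i/w^k$, which equal $s_i/z^k$ where $z\neq0$. This is a family in $\fQ^{[k]}$, with a $k$-tail where $\tau=0$, and it contracts to the given one. Rescaling $w$ is the action of $\CC^\times$.

Conversely, let $\rho:C'\to C$ be the contraction of a family which has a $k$-tail over our point in some fiber. Locally on the base, choose a section passing through the tail away from its node, and let $z_0$ be the value of $z$ on it. Since $R^1\rho_*\O=0$, there is a function $\varphi$ near the tail with a simple pole along this section and no other poles. The product $(z-z_0)\varphi$ is regular, so it comes from $C$. After correcting $\varphi$ by a regular function, this product is a function $\tau$ on the base. With $w=1/\varphi$, we get a map from $C'$ to the curve $z-z_0=\tau w$. It is an isomorphism on fibers, hence an isomorphism.

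As $s_0$ has only $k$ zeroes nearby, $s'_0$ does not vanish at the node. Its divisor is thus given by a monic polynomial of degree $k$ in $w$. For a unique choice of the section, the coefficient of $w^{k-1}$ is zero. Then $z_0=0$, and $w$ is unique up to scaling. The polynomial $s'_0$ and the polar parts of $s'_i/s'_0$ determine the $h'_{il}$, and $h_{il}=\tau^lh'_{il}$. The two constructions are mutually inverse. Finally, a base point of length $k$ is present exactly when all $h'_{il}$ vanish. $\square$

\medskip

{\tt Lemma 3.} {\em The functor $c_*$ is exact and preserves coherence. For a coherent sheaf $\mathcal F$ on $\fQ^{[k]}$ and all large $m$, restriction gives isomorphisms}
\[ c_*\mathcal F(mD)\cong\mathcal F|_{\fQ^k},\qquad c_*\mathcal F(-mD)\cong Rc_*\big(\mathcal F(-mD)|_{\fQ^{k-1}}\big). \]

\medskip

{\tt Proof.} The claim is local on the quasi-compact stack $\fQ^k$. By Lemma 2, $\mathcal F$ is a finitely generated $\ZZ^j$-graded $\R$-module $M$, and $c_*\mathcal F(-mD)=M_{(m,\dots,m)}$. The degree-$0$ part of $\R$ is a quotient of $\O_S$, and the first assertion follows.

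The kernel and cokernel of the $a$-th variable $\tau$ on $M$ are finitely generated over $\R/\tau$, so their $a$-th degrees are bounded below. Hence $M_{(-m,\dots,-m)}$ stabilizes, under multiplication by the product of the $\tau$'s, to the degree-$0$ part of the localization of $M$. This is the first isomorphism.

The complement of $\fQ^{k-1}$ is the union of the $j$ loci $\{h'=0\}$. By Mayer--Vietoris, we must show that the local cohomology of $M$ along any intersection of these loci vanishes in degree $(m,\dots,m)$. Resolve $M$ by finitely generated free graded modules over the polynomial ring in all $\tau$ and $h'$. Only finitely many terms matter. If the intersection involves the $a$-th locus, the local cohomology of a free module is spanned by monomials in which the $a$-th variables $h'$ have negative exponents and the $a$-th variable $\tau$ has a non-negative one. Their $a$-th degrees are bounded above. $\square$

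\section*{Wall-crossing}

Let $\fT_k\subset\fG$ be the stack of tails, i.e.\ the preimage of $\fQ^{[k]}$ in the exceptional case $(g,r,e)=(0,1,k)$. Let $\fT_k^\circ$ be the preimage of $\fQ^{k-1}$ in it. Using the evaluation map and the cotangent line at the heavy point, define classes in $K(Y)\otimes\gL^{\geq k}$:
\[ A_{k,i}=\ev_*(\A\otimes L^i),\qquad B_{k,i}=\ev_*\big(\A\otimes L^i|_{\fT_k^\circ}\big). \]
Locally on $Y$, the shadows of tails form the stack $[\Spec\O_Y[h'_{il}]/\CC^\times]$, as in Lemma 2, and $A_{k,i}$ is the degree-$i$ part of a finitely generated graded complex. So $A_{k,i}=0$ for $i\ll0$. By the local cohomology argument above, $A_{k,i}=B_{k,i}$ for $i\gg0$. Put
\[ A_k=\sum_{i\in\ZZ}A_{k,i}q^i,\qquad B_k=\sum_{i\geq0}B_{k,i}q^i,\qquad\mu_k=A_k-B_k. \]
Each $\mu_k$ is a Laurent polynomial, and $\mu(t):=\sum_{k\geq1}\mu_k$ is an input for $Y$.

\medskip

{\tt Example 2.} Let $X=Y=pt$ and $t=\nu\in\gL_+$. A shadow is just the divisor of light points. The stack $\fT_k^\circ$ is $[\M_{0,k+1}/S_k]$, and its shadow map is Kapranov's blow-down to $\PP^{k-2}$ taken modulo $S_k$. The theorem of \cite{G1} amounts to the equality $A_k=B_k$ for $k\geq2$.

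\medskip

Given an input $v$ for $Y$, we form generating functions $\Phi^k(v)$ and $\Phi^{[k]}(v)$ on the preimages of $\fQ^k$ and $\fQ^{[k]}$ in $\fG$. In a fixed genus $g\geq1$, we place $v(L)$ at unordered heavy points, multiply by $\A$, take the Euler characteristic, and sum over the degree and the number of heavy points. In genus $0$ we add one distinguished heavy point, place $1/(1-qL_0)$ there, and push forward by $\ev_0$. The exceptional case is omitted from $\Phi^{[k]}$. These functions are well defined by Lemmas 1 and 3. By property (a), $\Phi^0$ is the genus-$g$ descendent potential $\mathcal F_g^Y$ of \cite{G1} when $g\geq1$. In genus $0$, we have $\J_Y(v)=1-q+v+\Phi^0(v)$.

\medskip

{\tt Lemma 4.} {\em For $k\geq1$ we have $\Phi^{k-1}(v+\mu_k)=\Phi^k(v)$ in genus $g\geq1$, and $\Phi^{k-1}(v+\mu_k)=\Phi^k(v)+B_k$ in genus $0$.}

\medskip

{\tt Proof.} The term $B_k$ is the contribution of the exceptional case to $\Phi^{k-1}$. We omit it from now on. Write $\Phi(v;m)$ for a generating function with the extra factor $\O(mD)$. We claim that for $m\geq0$
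\begin{align}
\Phi^{[k]}(v;m)&=\Phi^{[k]}\Big(v+\sum_{-m\leq i<0}A_{k,i}q^i\Big),\label{e1}\\
\Phi^{[k]}(v;-m)&=\Phi^{[k]}\Big(v-\sum_{0\leq i<m}A_{k,i}q^i\Big),\label{e2}\\
\Phi^{k-1}(v;-m)&=\Phi^{k-1}\Big(v-\sum_{0\leq i<m}B_{k,i}q^i\Big).\label{e3}
\end{align}

On the smooth stack of curves with degrees, $D$ is a divisor with normal crossings. Its local branches $D_a$ correspond to the $k$-tails. The conormal bundle of a branch is $L\otimes L'$, the product of the cotangent lines at the node, with $L'$ on the tail. The normalized $j$-fold self-intersection of $D$ parameterizes curves on which $j$ unordered $k$-tails are singled out.

Filter $\O(mD)$ by the total order of the pole. The associated graded sheaf is the sum, over $j\geq0$, of the direct images from these $j$-fold strata of the $j$-th external power of $\bigoplus_{i=1}^m(LL')^{-i}$. The sheaf $\O(-mD)$ is locally resolved by the tensor product of the complexes $\O\to\O_{mD_a}$. With the Koszul sign rule these products glue to a global resolution. Filtering its terms by the total order of vanishing, we get the same formula with the complex $\bigoplus_{i=0}^{m-1}(LL')^i[-1]$.

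Pull this back to $\fG$. By (b), the $j$-fold stratum becomes the quotient by $S_j$ of the fiber product over $Y^j$ of $j$ copies of $\fT_k$ with the stack of gauged maps having $j$ more heavy points. The latter maps are again subject to the conditions defining $\fQ^{[k]}$, and are not exceptional. Pushing forward along the tails turns $(LL')^i$ into the input $A_{k,i}L^i$ at a new heavy point. Now the binomial formula gives \eqref{e1} and \eqref{e2}. Over $\fQ^{k-1}$ the tails lie in $\fT_k^\circ$, and the same argument gives \eqref{e3}.

Work modulo $\gL^{\geq p}$, so that only finitely many $(r,e)$ contribute. Apply Lemma 3 to the cohomology sheaves of the direct image of $\A$. For large $m$ it gives
\[ \Phi^{[k]}(v;m)=\Phi^k(v),\qquad\Phi^{[k]}(v;-m)=\Phi^{k-1}(v;-m). \]
The bound on $m$ does not depend on $v$, because the classes at the heavy points are pulled back by $c$. So we may choose $m$ first, and then use \eqref{e1}, followed by \eqref{e2} and \eqref{e3} with a shifted input:
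\begin{align*}
\Phi^k(v)&=\Phi^{[k]}\Big(v+\sum_{i<0}A_{k,i}q^i\Big)=\Phi^{[k]}\Big(v+\sum_{i<m}A_{k,i}q^i;-m\Big)\\
&=\Phi^{k-1}\Big(v+\sum_{i<m}A_{k,i}q^i-\sum_{0\leq i<m}B_{k,i}q^i\Big).
\end{align*}
For large $m$ the last input is $v+\mu_k$. $\square$

\medskip

For $g\geq1$, the functions $\Phi^k$ converge as $k\to\infty$ to the generating function $\Phi^\infty$ of gauged maps whose curve $C$ has no tails.

\medskip

{\tt Theorem 2.} {\em In every genus $g\geq1$ we have $\Phi^\infty(v)=\mathcal F_g^Y(v+\mu(t))$. In genus $0$,}
\[ 1-q+\sum_{k\geq1}A_k=\J_Y(\mu(t)). \]

\medskip

{\tt Proof.} Iterate Lemma 4. For $g\geq1$ this gives the first formula. In genus $0$ it gives
\[ \Phi^0(\mu_1+\dots+\mu_k)=\Phi^k(0)+B_1+\dots+B_k. \]
All terms of $\Phi^k(0)$ have degree $e>k$. Hence $\Phi^0(\mu(t))=\sum B_k$, and it remains to add $1-q+\mu(t)$ to both sides. $\square$

\section*{Fixed points}

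We now show that $1-q+\sum A_k=I(t)$. Let $\N$ be the stack of gauged maps with the fixed curve $C=\PP^1$ and the heavy point $z=\infty$. The group $\CC^\times$ acts by rotation. Let $q$ be the character of the coordinate $z$. By Lemma 1, the part $\N_e$ of degree $e$ is a Deligne--Mumford stack, proper over the space of shadows. That space is a vector bundle over $Y$ whose fiberwise linear functions have positive weights. So $\ev_*\A$ has a character in $K(Y)(\!(q)\!)$, in each degree.

The stack $\fT_k$ is the quotient of $\N_k$ by the group of affine transformations of $z$. The cotangent line at $\infty$ has the character $q^{-1}$, and dividing by translations removes a factor $1/(1-q)$. Therefore
\begin{equation}\label{e4}
1-q+\sum_{k\geq1}A_k=(1-q)\ch\,\ev_*\A|_{\N}.
\end{equation}

We use virtual localization in K-theory \cite{KS}: for a torus action on a Deligne--Mumford stack with an equivariant perfect obstruction theory, after passing to a finite cover of the torus, $\O^{virt}$ equals the direct image of $\O^{virt}_{fix}/\wedge(N^\vee)$ in localized K-theory. Here the virtual normal bundle $N$ is assumed to have a global resolution. Ours does, being made of line bundles and of direct images from families of curves. We apply the formula twice, first for the rotation and then for $T$.

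Trivialize $P$ at $\infty$. This presents $\N$ as the free quotient by $G$ of a stack mapping to $X^{ss}$. At a point fixed by rotation, $P$ acquires an equivariant structure, trivial at $\infty$. Such a bundle is canonically trivial over $\PP^1\setminus0$, and so is given by a rotation-fixed point of the affine Grassmannian. These points form one flag manifold for each $W$-orbit $O$ of cocharacters, and its $T$-fixed points are the $\xi\in O$. In the bundle given by $\xi$, the line bundle associated with $\lambda^\a$ has degree $\a(\xi)$. Its fibers have the characters $\lambda^\a$ at $\infty$ and $\lambda^\a q^{-\a(\xi)}$ at $0$. A fixed map $u$ is constant over $\PP^1\setminus0$, and all bubbles and light points lie over $0$.

Let $\Z_O$ be the stack of such fixed data, with the condition $u(\infty)\in X^{ss}$ dropped. For given $\beta$ and $n$, the map $u(\infty):\Z_O\to X$ is proper: in a one-parameter family with convergent $u(\infty)$, the section of $P\times_GX_0$ extends by Hartogs' theorem, and the stable limit has new bubbles only over $0$. The moving part $N$ of the tangent complex is defined on all of $\Z_O$. Hence we have a class
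\[ c_O=(1-q)\,u(\infty)_*\big(\A^{fix}/\wedge(N^\vee)\big), \]
expanded at $q=0$, with coefficients in $K_G(X)$. Here $\A^{fix}$ is formed from the virtual structure sheaf of $\Z_O$. The right side of \eqref{e4} equals $\sum_O\kappa(c_O)$. By Lemma 1 this sum is finite in each degree $e$, and it involves only classes with $\beta(H)>0$ or $\beta=0$.

We compute $c_O|_F$ by localization with respect to $T$. A fixed point consists of some $\xi\in O$, the constant section through a point of $F$, and a $T$-fixed configuration over $0$. For an integer $a$, the character of $R\Gamma(\O(a)(-\infty))$ is
\[ q^{-1}+\dots+q^{-a}\quad(a\geq0),\qquad-(1+q+\dots+q^{-a-1})\quad(a<0). \]
So $\wedge$ of the dual of $E\otimes R\Gamma(\O(a)(-\infty))$ equals $(E)_a$. The contribution is a product of three factors.

{\em The bundle.} Its tangent complex is $R\Gamma(\operatorname{ad}P(-\infty))[1]$, which includes the tangent space of the flag manifold. It contributes $\prod_\a(\lambda^\a)_{\a(\xi)}=\Delta_\xi$.

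{\em The section.} Its class is $\beta_F(\xi)$. Its normal deformations form the complex $\bigoplus_\a N_\a\otimes R\Gamma(\O(\a(\xi)))$. Restriction of the direct image to $F$ cancels the fiber at $\infty$. What remains contributes $Q^{\beta_F(\xi)}/\prod_\a(N_\a)_{\a(\xi)}$.

{\em The configuration over $0$.} If it is empty, it contributes $1$. A single light point at $0$ contributes $t(q)/(1-q)$, the denominator coming from moving the point. A bubble contributes $1/(1-q)$ for moving the node and $1/(1-qL_0)$ for smoothing it. The rest of its contribution is the corresponding term in the localization formula for $(\ev_0)_*(\O^{virt}\prod t(L_i))^{S_n}|_F$. In all three cases the torus acts on the fiber $X$ over $0$ through $\lambda q^{-\xi}$. The total is $\J_X(t)|_F(\lambda q^{-\xi},q)/(1-q)$.

Multiplying the factors, we find
\[ c_O=\sum_{\xi\in O}\Delta_\xi\,\SS^\xi\J_X(t). \]
Together with \eqref{e4} and Theorem 2, this proves all claims of Theorem 1 except surjectivity.

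The term of $\mu(t)$ with $\beta=0$ and $n=1$ is $\kappa(t)$. Every other term contains some $Q^\beta\in\gL_+$ or has degree at least $2$ in $t$. So changing $t$ by $\delta$ with coefficients in $\gL^{\geq p}$ changes $\mu(t)$ by $\kappa(\delta)$ modulo $\gL^{\geq p+1}$. Since $\kappa$ is onto, the equation $\mu(t)=v$ is solved by successive approximations. Theorem 1 is proved. $\square$

\medskip

{\tt Remark.} {\em Twisted theories.} Let $U$ be a representation of $G$, and $y$ a formal variable with $\Psi^ry=y^r$. The J-function of $Y$ {\em twisted by $U$} is defined by multiplying $\O^{virt}$ by the power series
\[ \wedge\big(y\,(R\pi_*U(-x_0))^\vee\big), \]
where $\pi$ is the universal curve and $x_0$ is the distinguished point. Multiply $\A$ in genus $0$ by the same class, formed from the bundle $P\times_GU$ on $C$. It factorizes as required in Lemma 4, because the kernel of restriction to the complement of the tails is the sum of the bundles $U(-\text{node})$ on the tails. So the proof goes through modulo each power of $y$. The contribution of a fixed point acquires the factor
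\[ \Delta^U_\xi(y)=\prod_{\text{weights $\a$ of $U$}}(y^{-1}\lambda^\a)_{\a(\xi)}. \]
Thus Theorem 1 holds over $\gL[[y]]$ for the twisted cone of $Y$, with $\Delta_\xi\Delta_\xi^U(y)$ in place of $\Delta_\xi$.

\section*{Corollaries}

In the formulas below, $\kappa$ is applied to sums over $W$-orbits, as in Theorem 1. The first corollary answers the question of \cite{Yan} for all free projective quotients.

\medskip

{\tt Corollary 1.} {\em Let $X=V$ be a representation of $G$. Then $\L_{V\git G}$ consists exactly of the series
\[ (1-q)\,\kappa\sum_\xi Q^\xi\,\phi(\lambda q^{-\xi},q)\,\frac{\prod_{\text{\rm roots}\ \a}(\lambda^\a)_{\a(\xi)}}{\prod_{\text{\rm weights $\a$ of $V$}}(\lambda^\a)_{\a(\xi)}}, \]
where
\[ \phi(\lambda,q)=a(\lambda,q)\,e^{\sum_{r>0}\Psi^r(\nu)/r(1-q^r)}, \]
$\nu\in K_G(pt)\otimes\gL_+$, $a\in1+K_G(pt)[q^{\pm1}]\otimes\gL_+$, and the Adams operations act on both $K_G(pt)$ and $\gL$.}

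\medskip

{\tt Proof.} Stable maps to $V$ are constant. So $\J_V$ is the J-function of the point over the $\lambda$-algebra $K_G(pt)\otimes\gL$. By \cite{G3}, the range of that function consists of the series $(1-q)\phi$ with $\phi$ as above. (The case $a=1$ is the theorem of \cite{G1}.) Apply Theorem 1. $\square$

\medskip

For the next corollary, suppose that $T$ also acts freely on its semistable locus, with projective quotient $X\git T$. Let $\gL$ contain the Novikov variables for $T$, and let $W$ act on $\gL$ through them. Identifying the monomials which have the same class for $G$ gives a $W$-invariant specialization $\gL\to\overline\gL$. For $t\in K_T(X)[q^{\pm1}]\otimes\gL_+[[y]]$ put
\[ I_y(t)=\sum_\xi\Delta_\xi^{\mathfrak g/\mathfrak t}(y)\,\SS^\xi\J_X(t). \]

\medskip

{\tt Corollary 2} (abelian/non-abelian correspondence). {\em The $W$-invariant points of the cone of $X\git T$ twisted by $\mathfrak g/\mathfrak t$ are exactly the restrictions to $X\git T$ of the series $I_y(t)$ with $W$-invariant $t$. If such a $t$ is polynomial in $y$ modulo each $\gL^{\geq p}$, then setting $y=1$ in $I_y(t)$, specializing to $\overline\gL$, and applying $\kappa$ gives a point of $\L_{X\git G}$. Every point of $\L_{X\git G}$ over $\overline\gL$ arises in this way.}

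\medskip

{\tt Proof.} Apply the Remark to the group $T$. The map $t\mapsto\mu(t)$ commutes with $W$. By averaging, the successive approximations can be chosen $W$-invariant. This proves the first claim. The specialization commutes with the Adams operations and takes $t$ to an input $\bar t$ with coefficients in $K_T(X)^W=K_G(X)$. Since $\Delta_\xi^{\mathfrak g/\mathfrak t}(1)=\Delta_\xi$, the resulting series is $I(\bar t)$. By averaging again, every $\bar t$ has a $W$-invariant lift independent of $y$. The remaining claims follow from Theorem 1. $\square$

\medskip

This is the correspondence conjectured in \cite{GY}, with a precise meaning given to the limit $y\to1$. The limit has to be taken before restricting to a quotient, because the denominators $1-\lambda^{-\a}$ are not invertible in the non-equivariant K-ring of $X\git T$.

Finally, let $V$ be a vector bundle of rank at least $p$ over a projective manifold $B$. Tensoring it by a line bundle, we may assume that $V^\vee$ is globally generated. Let $X$ be the total space of $V\otimes\CC^p$, with the action of $G=GL_p$. Then $X$ is semi-projective, and $Y=Gr(p,V)$ for a suitable polarization. Under the identification $K_G(X)=K_G(B)$, the function $\J_X$ is the J-function of $B$ with $\O^{virt}$ multiplied by $\wedge\big((R^1\pi_*V(-x_0)\otimes\CC^p)^\vee\big)$. Its coefficients are symmetric Laurent polynomials in $\lambda_1,\dots,\lambda_p$. The fixed locus is $B$, with normal bundle $\bigoplus\lambda_iV$. So Theorem 1 reads as follows.

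\medskip

{\tt Corollary 3.} {\em As $f$ runs over the range of this twisted J-function of $B$, the series
\[ \kappa\sum_{\xi\in\ZZ^p}Q^{\xi_1+\dots+\xi_p}\,f(\lambda_1q^{-\xi_1},\dots,\lambda_pq^{-\xi_p},q)\,\frac{\prod_{i\neq j}(\lambda_i/\lambda_j)_{\xi_i-\xi_j}}{\prod_i(\lambda_iV)_{\xi_i}} \]
sweep out the cone of $Gr(p,V)$, whether or not $V$ splits. Here $\kappa$ takes the $\lambda_i^{-1}$ to the K-theoretic Chern roots of the tautological subbundle.}

\end{document}
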